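\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\TC}{\mathrm{top}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Tie}{\mathrm{Tie}}

\title{Can a Short Knockout Tournament Guarantee a Strong Winner?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A single-elimination (SE) tournament on $n$ players can be won, under a suitable seeding, by a player who beats only $\log n$ opponents. We ask whether every short knockout format has this weakness, when a player may be entered more than once. Such formats are known as voting trees. For every $\varepsilon>0$ we construct one with $O(\log n)$ rounds, and hence polynomial size, whose winner beats at least $(1/2-\varepsilon)n$ players, whatever the match outcomes and the seeding. The winner also has at least $3/4-\varepsilon$ times the largest Copeland score. No voting tree of any size can improve either constant, and any linear guarantee needs $(2-o(1))\log n$ rounds. To our knowledge, the best previous guarantee for polynomial size was of order $\log n$.
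\end{abstract}

\section{Introduction}

The appeal of a single-elimination (SE) tournament is its speed: $\log n$ rounds produce a champion among $n$ players. Its drawback is that the champion may owe the title to the seeding. The \emph{tournament fixing problem} asks whether, given all pairwise outcomes, some seeding makes a chosen player win \cite{VAS09,Vas10}. The problem is NP-hard \cite{AGM14}, but the answer is very often yes. Kim, Suksompong, and Vassilevska Williams \cite{KSV15} showed that the players chosen by the Copeland, Slater, and Markov solutions can all win. They also showed that so can everyone else, with high probability, if a linear ranking is perturbed by upsets at rate $C\ln n/n$ for a large constant $C$. Manurangsi and Suksompong \cite{MS21} extended this to a more general random model. So the ability to win an SE tournament says very little about a player's strength.

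This leads to a question of design. Is there a knockout format, not much longer than the usual one, that \emph{only} strong players can win? The standard framework is that of \emph{voting trees}, which we simply call \emph{brackets}. A bracket is a binary tree of matches, fixed in advance, in which a player may occupy several leaves. Its \emph{guarantee} is the smallest possible out-degree of its winner, over all tournaments. A guarantee therefore holds under every seeding, that is, under every assignment of players to the labels on the leaves.

Moulin \cite{Mou86} proved that no bracket always selects a Copeland winner when $n$ is large. Fischer, Procaccia, and Samorodnitsky \cite{FPS11} asked how well the Copeland score can be approximated. They showed that no bracket achieves a ratio above $3/4+o(1)$, and that a \emph{random} bracket of polynomial size achieves $1/2-o(1)$ in expectation. For a fixed bracket they had only the guarantee $\log n$ of the ordinary SE tournament. Iglesias, Ince, and Loh \cite{IIL14} raised this to $\Omega(\sqrt n)$ with a tree of superpolynomial size. Linear guarantees, and hence constant ratios, follow from Horan's theorems on which rules brackets can implement \cite{Hor12,Hor13} (see also \cite{BBH16}). Those are algebraic existence results and give no useful bound on size or depth. We know of no earlier bracket of polynomial size with a guarantee of larger order than $\log n$.

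\paragraph{Results}
We show that a constant factor more rounds is enough to do essentially as well as any bracket can.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is a constant $C$ such that, for all sufficiently large $n$, there is a bracket with at most $C\log n$ rounds whose winner $w$ satisfies
\[
out(w)\ge\left(\tfrac12-\varepsilon\right)n
\qquad\text{and}\qquad
out(w)\ge\left(\tfrac34-\varepsilon\right)\max_v out(v)
\]
in every tournament on $n$ players. The bracket enters every player, has at most $n^C$ leaves, and can be constructed in polynomial time.
\end{theorem}

The point of the theorem is the number of rounds. Even at unlimited size, the constant $1/2$ cannot be improved because of nearly regular tournaments, and $3/4$ cannot be improved by \cite{FPS11}. In Section~\ref{sec:rounds} we show that any linear guarantee needs $(2-o(1))\log n$ rounds. We also show that the best guarantee with $\log n+r$ rounds is $2^{\Theta(r)}$ for $\log\log n\le r\le\log n$. Our constant $C$ is large, and we do not try to optimize it.

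The difficulty is that a bracket never learns who won a match. It can only pass the winner on, and one unexpectedly strong player can overwrite any computation in progress. In Section~\ref{sec:structure} we find, in $O(\log n)$ rounds, a player together with a path of length at most five from it to every other player. In Section~\ref{sec:compute} we use these paths to make a bracket evaluate Boolean formulas about the tournament and output the player they name. Only partial information about the tournament is available in this way. Section~\ref{sec:copeland} shows that it is enough.

\paragraph{Preliminaries and Notation}
Logarithms are to base two. We write $x\succ x'$ if $x$ beats $x'$, and $x\succeq x'$ if $x\succ x'$ or $x=x'$. The winner of their match is $x\circ x'$, with $x\circ x=x$. The number of players that $x$ beats is $out(x)$.

A \emph{bracket} on $N$ labels is a rooted binary tree whose leaves carry labels from $\{1,\dots,N\}$. Its input is a list $X=(x_1,\dots,x_N)$ of players, \emph{not necessarily distinct}, and it is evaluated by applying $\circ$ at each internal node. Its depth is its number of rounds. Since $x\circ x=x$, any bracket can be made balanced without changing its depth or its winner. We use the same symbol for a bracket and for its winner. When brackets are substituted for the labels of another bracket, depths add.

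A bracket is \emph{full} if every label occurs in it. For a list $L$, we write $[L]$ for a full bracket on $L$ of depth $\lceil\log|L|\rceil$. We often use the following fact:
\begin{equation}\label{eq:basic}
\begin{minipage}{0.85\textwidth}
If a nonempty set $G$ of input players beats all the other input players, then the winner of a full bracket lies in $G$.
\end{minipage}
\end{equation}
A list $L$ \emph{dominates} a player $x$ if $z\succeq x$ for some $z\in L$. It dominates a list if it dominates every entry. Following \cite{IIL14}, let
\[
\Lambda(x;L)=[\,(x\circ z)_{z\in L}\,].
\]
By \eqref{eq:basic}, this is a member of $L$ who beats $x$ if there is one, and is $x$ otherwise. If $L$ dominates $x$, then $\Lambda(x;L)\in L$ and $\Lambda(x;L)\succeq x$.

For a set or tuple $Q$ of players, the \emph{top cycle} $\TC(Q)$ consists of those who reach all of $Q$ by directed paths within $Q$. It is strongly connected and beats the rest of $Q$. A \emph{module} of $Q$ is a nonempty set $M\subseteq Q$ such that each player of $Q\setminus M$ beats all of $M$ or loses to all of $M$. A tournament is \emph{prime} if its only modules are the singletons and the whole set.

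If $\TC(Q)$ has more than one player, its maximal proper modules partition it. We call them the \emph{blocks} of $Q$. The quotient tournament on the blocks is prime, is strongly connected, and has at least three vertices \cite{Gal67}. Each of its vertices lies on a directed triangle \cite{Moo68}. If $\TC(Q)$ is a single player, that player forms the only block. The \emph{cells} of $Q$ are its blocks together with $Q\setminus\TC(Q)$.

The \emph{outline} of a tuple records which positions lie in the top cycle, which of these share a block, and which blocks beat which. Tuples of a given length have finitely many outlines.

\section{Structural Results}\label{sec:structure}

Our first tool says that a bracket can act on the outline of a tuple in any way we like. It is a form of Horan's theorem \cite{Hor12,Hor13}, which rests on work of Mar\'oti \cite{Mar02}; see also Bulatov \cite{Bul06}. We include a direct proof. The lemma gives no bound on depth, and we apply it only to tuples of constant length.

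\begin{lemma}\label{lem:select}
Fix $m$, and let $f$ assign to each outline of length $m$ a position in its top cycle. There is a full bracket whose winner on every tuple $(q_1,\dots,q_m)$ is $q_{f(O)}$, where $O$ is the outline of the tuple.
\end{lemma}

\begin{proof}
Let $O_1,\dots,O_r$ be the outlines with at least three blocks, and let $P_1,\dots,P_r$ be their quotients. Represent all players outside the top cycle by a symbol $\bot$ that loses to every block. Passing from players to $P_i\cup\{\bot\}$ respects $\circ$. So the block of the winner of a full bracket depends only on the outline.

Let $\mathcal R\subseteq P_1\times\dots\times P_r$ be the set of vectors of winning blocks of full brackets. It is closed under coordinatewise $\circ$, and under playing one more match against any label. We claim that $\mathcal R$ is the whole product, and we prove this for every family of distinct outlines by induction on $r$. For $r=1$ it follows from strong connectivity, since one more match moves the winner to any block that beats it.

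Let $r\ge2$. By induction, every projection of $\mathcal R$ that omits one coordinate is onto. Put $P=P_r$. For $b\in P_1\times\dots\times P_{r-1}$, let $F(b)=\{a\in P:(b,a)\in\mathcal R\}$. Each fiber $F(b)$ is nonempty.

\emph{Some fiber has two elements.} Otherwise $\mathcal R$ is the graph of a map $\phi$ that respects $\circ$. Fix all arguments of $\phi$ but one. The resulting map is onto $P$, and its preimages are modules, so it is injective by primality.

Suppose $r\ge3$. Take $a\succ a'$ in $P_1$ and $c\succ c'$ in $P_2$. Then $\phi(a,c,\dots)=\phi(a,c',\dots)\circ\phi(a',c,\dots)$ equals one of its two factors, contradicting injectivity.

Suppose $r=2$, so that $\phi$ is an isomorphism. If a label has values $\alpha$ in $O_1$ and $\beta$ in $O_2$, then $\phi(a\circ\alpha)=\phi(a)\circ\beta$ for all $a\in P_1$. If $\alpha=\bot$, then $\beta$ beats no block, so $\beta=\bot$. Otherwise, taking $a\prec\alpha$ gives $\beta=\phi(\alpha)$. Thus $O_1=O_2$, a contradiction.

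\emph{Some fiber equals $P$.} Let $\mathcal F$ be the family of nonempty subsets of fibers. It contains all singletons and is closed under $F\circ F'=\{a\circ a':a\in F,\ a'\in F'\}$. Choose $p$ so that
\[
D=\{q:p\succ q,\ \{p,q\}\in\mathcal F\}
\]
is nonempty. Some vertex beats $p$, so $D\cup\{p\}\ne P$, and hence $D\cup\{p\}$ is not a module. Let $z$ be an outside vertex that beats one of its members and loses to another.

If $p\succ z$, then $z\succ q$ for some $q\in D$, and $\{p,q\}\circ\{z\}=\{p,z\}$ puts $z$ in $D$. This is impossible, so $p\succ q\succ z\succ p$ for some $q\in D$. Then $\mathcal F$ contains the triangle $\{p,q\}\circ(\{p,q\}\circ\{z\})=\{p,q,z\}$.

Let $K\in\mathcal F$ be a maximal strongly connected set containing this triangle. If $K\neq P$, some $z'\notin K$ beats one member of $K$ and loses to another. The set $\{z'\}\circ K$ contains $z'$ and meets $K$. Each further multiplication by $K$ keeps these elements and adds all in-neighbors in $K$ of the members of $K$ already present. So the strongly connected set $K\cup\{z'\}$ lies in $\mathcal F$, a contradiction. Hence $K=P$.

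\emph{Every fiber equals $P$.} Suppose $F(b)=P$ and $b\circ b'=b'$. Then $F(b')\supseteq P\circ F(b')$, so $F(b')$ is closed under taking in-neighbors and equals $P$. Every vector is reached from $b$ by such steps, because each $P_i$ is strongly connected. This proves the claim.

For each position $j$, now form $t_j=(\cdots((q_j\circ d_1)\circ d_2)\cdots)\circ d_m$, where the $d_l$ are full brackets. By the claim, we may prescribe their winning blocks separately for each outline $O$. If $f(O)=j$, put every $d_l$ in a block beaten by $q_j$, so that $t_j=q_j$. If $f(O)\ne j$, let the $d_l$ move the winner along a path to a block beaten by $q_{f(O)}$, and keep it there. Then $[t_1,\dots,t_m]=q_{f(O)}$. This bracket is full, so it is also correct when the top cycle is a single player.
\end{proof}

When we describe a rule $f$ below, it is understood to select the first position of the top cycle on any outline for which the description does not name a position there.

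\subsection{Short paths in few rounds}

A \emph{ladder} of height $d$ is a sequence $L_0,\dots,L_d$ of lists of brackets such that, on every input, each list dominates the next. Given $x\in L_d$, put $p_d=x$ and $p_{i-1}=\Lambda(p_i;L_{i-1})$. This gives the \emph{route} $p_0\succeq p_1\succeq\dots\succeq p_d=x$, with $p_0\in L_0$. On a given input, the route depends only on the player $x$. If $d$ is constant and the lists have polynomial length, computing it takes $O(\log N)$ further rounds.

The rounds of an SE tournament form a ladder of height $\log N$ below its winner. We need constant height.

\begin{theorem}\label{thm:ladder}
There is a ladder of height $5$ from a single bracket $y$ to the input list $X$, whose lists have polynomial length and whose brackets have depth $O(\log N)$.
\end{theorem}

The proof uses three lemmas. The first is the classical amendment procedure \cite{Ban85}.

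\begin{lemma}\label{lem:amend}
There is a ladder of height $2$ from a single bracket to $X$, with lists of length at most $N$ and brackets of depth less than $N$.
\end{lemma}

\begin{proof}
For $j=1,\dots,N$, let $v_j$ be the current $j$th entry, and replace each later entry $z$ by $z\circ v_j$. By induction, after step $j$ every later entry is $\succeq v_1,\dots,v_j$. So $v_N$ dominates $(v_1,\dots,v_N)$. Each $x_i$ either survives to become $v_i$ or is beaten by some $v_j$.
\end{proof}

The second finds a short list that contains a $3$-king, without telling us which member it is.

\begin{lemma}\label{lem:list}
There is a list $U(X)$ of $\lceil\log N\rceil+1$ brackets of depth $O(\log N)$ with the following property. On every input, some $u\in U(X)$ has, for each $x\in X$, players $b,a\in X$ with $u\succeq b\succeq a\succeq x$.
\end{lemma}

\begin{proof}
Pad $X$ by repetitions to length $2^k$, where $k=\lceil\log N\rceil$, and play an SE tournament. Let $S_i$ list the $2^i$ survivors of round $k-i$, so that $S_0,\dots,S_k$ is a ladder. Put $u_i=[\,(\Lambda(x;S_i))_{x\in X}\,]$ and $U(X)=(u_0,\dots,u_k)$.

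Let $C_i$ be the set of players of $X$ who beat all of $S_i$. Then $\Lambda(x;S_i)=x$ for $x\in C_i$, and $\Lambda(x;S_i)\in S_i$ otherwise. By \eqref{eq:basic}, $u_i\in C_i$ whenever $C_i\ne\emptyset$.

If $C_0=\emptyset$, then $u_0$ dominates $X$. Otherwise, since $C_k=\emptyset$, there is an $i$ with $C_i\neq\emptyset$ and $C_{i+1}=\emptyset$. Then $u_i$ beats $S_i$, which dominates $S_{i+1}$, which dominates $X$.
\end{proof}

The third shortens a ladder \emph{without changing its top list}.

\begin{lemma}\label{lem:short}
Suppose we have a ladder of height $6$ from a list $R\supseteq U(X)$ to $X$, with lists of polynomial length. With $O(\log N)$ further rounds we obtain a ladder $R,L_1,L_2,X$, where $|L_1|=|L_2|=|U(X)|\,N^3$.
\end{lemma}

\begin{proof}
For each $(u,b,a,x)\in U(X)\times X^3$, form the tuple consisting of $u$ and the routes to $b$, $a$, and $x$. Call $u$ and the first entries of the routes its \emph{roots}. They belong to $R$. Every entry is reachable from a root, so some root is in the top cycle.

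Use Lemma~\ref{lem:select} to select entries $z_0\succeq z_1\succeq z_2$, with $z_0$ a root, as follows. Suppose that $x$ is in the top cycle and that the quotient has a walk of length $1$, $2$, or $3$ from the block of a root to the block of $x$. Then take that root and representatives of the interior blocks of the walk, repeating the root if necessary. In all other cases, let $z_0=z_1=z_2$ be a root in the top cycle.

We claim that $z_2\succeq x$ whenever $u\succeq b\succeq a\succeq x$. This is clear if $x$ is outside the top cycle or the top cycle is a single player. Otherwise $u$, $b$, and $a$ are in the top cycle. If $u$ and $x$ lie in different blocks, these four players give the required walk. If they lie in the same block, a triangle through that block gives it.

Let $L_1$ and $L_2$ list all the $z_1$ and all the $z_2$. Then $R$ dominates $L_1$, and $L_1$ dominates $L_2$. By the claim and Lemma~\ref{lem:list}, $L_2$ dominates $X$.
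\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ladder}]
We recursively build a list $R(X)$ and a ladder of height $3$ from $R(X)$ to $X$. The idea is that $R(X)$ is ready early. One recursive call can therefore start from the top lists of the others without waiting for their ladders.

For $2\le N\le N_0$, where $N_0$ is a large constant, use Lemma~\ref{lem:amend} and repeat the bottom list. For $N>N_0$, put $m=\lceil\sqrt N\rceil$ and cover $X$ by $m$ lists $X_1,\dots,X_m$ of length $m$. Let $Y$ be the concatenation of $R(X_1),\dots,R(X_m)$, let $N'=|Y|$, and set
\[
R(X)=R(Y)\cup U(X).
\]
Place the ladder for $Y$ above the level-by-level union of the ladders for the $X_g$. This gives a ladder of height $6$ from $R(X)$ to $X$. Shorten it by Lemma~\ref{lem:short}. All lists have length at most $N^5$.

By induction, $|R(X)|\le6\log N$. Indeed, $N'\le6m\log m\le N^{2/3}$, and so $|R(X)|\le4\log N+\lceil\log N\rceil+1\le 6\log N$.

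Let $e(N)$ be the depth of $R(X)$, and let $t(N)$ be the depth of the whole ladder. For an absolute constant $c$,
\begin{align*}
e(N)&\le\max\{e(m)+e(N'),\ c\log N\},\\
t(N)&\le\max\{t(m),\ e(m)+t(N'),\ e(N)\}+c\log N .
\end{align*}
Put $\psi(N)=\log N-\frac12\sqrt{\log N}$, so that $\psi(N)\ge\frac12\log N$. Since $N'\ge m$, we have
\[
\psi(m)+\psi(N')\le\log N+O(\log\log N)-\sqrt{\tfrac12\log N}\le\psi(N)
\]
for $N>N_0$. Induction gives $e(N)\le A\psi(N)\le A\log N$ for a large constant $A$. Since $m,N'\le N^{2/3}$, a second induction gives $t(N)\le3(A+c)\log N$.

Finally, apply Lemma~\ref{lem:amend} to $R(X)$. This list has length $O(\log N)$, so we add two levels at a cost of $O(\log N)$ rounds.
\end{proof}

\section{Computing Inside a Bracket}\label{sec:compute}

Call a Boolean formula \emph{shallow} if it has depth $O(\log N)$ over binary OR and NOT. Conjunctions and disjunctions of polynomially many bits, counting, and arithmetic on numbers of $O(\log N)$ bits all have shallow formulas that can be constructed in polynomial time \cite{Vol99}. So does any composition of a constant number of these operations.

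Call $X$ \emph{nontrivial} if none of its players beats all its other players. The next theorem lets a bracket run a shallow formula and output the player it names.

\begin{theorem}\label{thm:compile}
To each nontrivial list $X$ we can associate tuples $A_1,\dots,A_N$ of its players, of a fixed constant length, with $x_j$ in a fixed position of $A_j$, such that the following hold. For a nonempty set $J$ of labels, write $A_J$ for the concatenation of the $A_j$ with $j\in J$.
\begin{enumerate}
\item[(a)] Each $A_J$ has at least three blocks. If $J\subseteq J'$, then players in different cells of $A_J$ are in different cells of $A_{J'}$.
\item[(b)] Fix a constant $c$. Suppose that shallow formulas compute a label $j^*$ from the outlines of the $A_J$ with $|J|\le c$. Suppose also that, for every nontrivial $X$, we have $x_{j^*}\in\TC(A_J)$ for some $J\ni j^*$ with $|J|\le c$. Then there is a full bracket of depth $O(\log N)$ whose winner is $x_{j^*}$ for every nontrivial $X$.
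\end{enumerate}
\end{theorem}

Throughout this section, $X$ is nontrivial and $y$ comes from Theorem~\ref{thm:ladder}. The bracket $y$ is full, since it must be won by any player who beats everyone else. Call a set or tuple $Q$ \emph{rooted} if $y\in\TC(Q)$. A union of rooted sets is rooted. The top cycle of a rooted set consists of the players who reach $y$ within it.

Let $Q(x)$ be the tuple consisting of $x$, the route from $y$ to $x\circ y$, and the route from $y$ to $y$. It is rooted, and it is strongly connected if $x\succeq y$.

\paragraph{Reading and computing}
Let $\Gamma=(y,b,a)$ be brackets with $y\succ b\succ a\succ y$. Encode false by $y$ and true by $a$. Then $\circ$ computes OR, and $t\mapsto((t\circ b)\circ a)\circ y$ computes NOT. (Iglesias, Ince, and Loh \cite{IIL14} used a triangle in a similar way to do arithmetic.)

In a rooted tuple containing $\Gamma$, both $y$ and $a$ are in the top cycle. If the tuple has constant length, Lemma~\ref{lem:select} therefore encodes any property of its outline as such a bit. So we can evaluate a shallow formula in these properties with $O(\log N)$ further rounds. What remains is to choose $\Gamma$ so that the result can control other players.

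\paragraph{Anchored sets}
For $\Gamma\subseteq Q$, let $\langle\Gamma\rangle_Q$ be the smallest module of $Q$ containing $\Gamma$. A module restricts to a module of any subset that it meets, so $\langle\Gamma\rangle_Q$ can only grow when $Q$ grows. A rooted set $Q\supseteq\Gamma$ is \emph{anchored} by $\Gamma$ if $\langle\Gamma\rangle_Q$ contains every player of $Q$ who beats $y$. It follows that a union of sets anchored by $\Gamma$ is anchored by $\Gamma$.

\begin{lemma}\label{lem:anchor}
Let $Q\supseteq\Gamma$ be rooted. If $Q$ is anchored by $\Gamma$, then $\Gamma$ meets three blocks and $\langle\Gamma\rangle_Q\supseteq\TC(Q)$. If it is not, then $\Gamma$ lies in one block.

Moreover, if $Q'\subseteq Q$ are both anchored by $\Gamma$, then players in different cells of $Q'$ are in different cells of $Q$.
\end{lemma}

\begin{proof}
A module containing two vertices of a directed triangle contains the third. So $\Gamma$ lies in one block or meets three. In the first case, $\langle\Gamma\rangle_Q$ stays inside that block and another block beats $y$, so $Q$ is not anchored. In the second case, no proper module of $\TC(Q)$ contains $\Gamma$. Hence $\langle\Gamma\rangle_Q\supseteq\TC(Q)$, which contains every player who beats $y$.

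Now let $p,q$ be in different cells of $Q'$, with $p\in\TC(Q')\subseteq\TC(Q)$. Let $M$ be the block of $p$ in $Q$. Then $M'=M\cap\TC(Q')$ is a module of $\TC(Q')$, and it is proper because it does not contain $\Gamma$. So $M'$ lies in the block of $p$ in $Q'$. This shows $q\notin M$ if $q\in\TC(Q')$. If $q\notin\TC(Q')$, use strong connectivity to find $z\in\TC(Q')\setminus M$ beaten by $M'$. Then $p\succ z\succ q$, and again $q\notin M$.
\end{proof}

By Lemma~\ref{lem:select}, select from $\TC(Q(x))$ a triangle $\Gamma_x=(y,b_x,a_x)$, oriented as above, that meets three blocks. If the top cycle is a single player, take $\Gamma_x=(y,y,y)$. Call a player $x\succ y$ a \emph{hub} if for every $x'\in X$ there is $h\in X$ such that $Q(x)\cup Q(h)\cup Q(x')$ is anchored by $\Gamma_x$.

\begin{lemma}\label{lem:hub}
There is a bracket $x^*$ of depth $O(\log N)$ whose winner is a hub.
\end{lemma}

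\begin{proof}
We first show that a hub exists. Since $X$ is nontrivial, some player beats $y$. For $x,x'\succ y$, say that $x$ \emph{absorbs} $x'$ if $Q(x)\cup Q(x')$ is anchored by $\Gamma_x$. This set is strongly connected, so in that case $\Gamma_x$ generates all of it. Every such $x$ absorbs itself.

Of any two players who beat $y$, one absorbs the other. Otherwise the block of $y$ in $Q(x)\cup Q(x')$ contains both $\Gamma_x$ and $\Gamma_{x'}$. It then contains both $Q(x)$ and $Q(x')$, although it is a proper subset of their union.

Every tournament has a king, a vertex that reaches all others in at most two steps. So there is an $x\succ y$ such that, for each $x'\succ y$, some $h$ is absorbed by $x$ and absorbs $x'$. In $Q(x)\cup Q(h)\cup Q(x')$, the module generated by $\Gamma_x$ contains $Q(h)\supseteq\Gamma_h$, and hence $Q(x')$. So this set is anchored by $\Gamma_x$. If instead $x'\preceq y$, then $Q(x')\subseteq Q(x)\cup\{x'\}$, and $h=x$ works. Thus $x$ is a hub.

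To find a hub, we let each candidate test itself. For each label $j$, put $x=x_j\circ y$. By Lemma~\ref{lem:anchor}, the condition defining a hub is an AND of ORs of properties of outlines. Evaluate it in the triangle $\Gamma_x$, and call the result $\beta$. From the tuple $(Q(x),\beta)$, select $x$ if $\beta$ and $y$ are in different blocks, and select $y$ otherwise.

If $x\succ y$, this yields $x$ when $x$ is a hub and $y$ when it is not. If $x=y$, every value in the evaluation still lies in $\Gamma_x\subseteq\TC(Q(x))$, and the selection yields $y$ in either case. So we have $N$ brackets, each won by a hub or by $y$, and at least one is won by a hub. Hubs beat $y$, so a full bracket on these is won by a hub.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compile}]
Put $\Gamma=\Gamma_{x^*}=(y,b,a)$. For labels $j$ and $h$, let $A_{j,h}$ be the concatenation of $\Gamma$, $Q(x^*)$, $Q(x_h)$, and $Q(x_j)$. It is a rooted tuple of brackets of depth $O(\log N)$. Let $h(j)$ be the least $h$ for which it is anchored by $\Gamma$, and set $A_j=A_{j,h(j)}$. Every $A_J$ is anchored, so Lemma~\ref{lem:anchor} gives (a).

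For (b), a \emph{choice} is a sequence $(j_1,h_1,\dots,j_c,h_c)$ of labels. It determines a rooted tuple $A$ of constant length $\lambda$, the concatenation of the $A_{j_s,h_s}$. There are $N^{2c}$ choices, and we can read their outlines into $\Gamma$. From these outlines, shallow formulas compute all the $h(j)$, then the outlines of the $A_J$, and then $j^*$.

\emph{Mark} the first choice for which $j_1=j^*$, $h_s=h(j_s)$ for all $s$, and $x_{j_1}\in\TC(A)$. One exists by hypothesis. For every choice we obtain a bracket $\gamma$, equal to $a$ if the choice is marked and to $y$ otherwise.

In the marked tuple, the quotient has a walk of positive length at most $\lambda$ from the block of $x_{j^*}$ to the block of $y$. Taking representatives, and repeating some if necessary, gives entries
\[
y=z_0\preceq z_1\preceq\dots\preceq z_\lambda=x_{j^*}.
\]
We fix their positions as a function of the outline, and construct brackets for them in order.

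Suppose we have $z_0,\dots,z_{t-1}$. For every choice, apply Lemma~\ref{lem:select} to $(A,\gamma,z_0,\dots,z_{t-1})$ with the following rule. If $y$ and $\gamma$ lie in different blocks, select the position prescribed for $z_t$ by the part of the outline that concerns $A$. Otherwise select $z_{t-1}$.

For the marked choice, the added entries already occur in $A$, and $A$ is anchored. So the result is $z_t$. For any other choice we have $\gamma=y$. The player $z_{t-1}$ is in the top cycle, because it reaches $y$ through the earlier $z$'s and $y$ reaches all of $A$. So the result is $z_{t-1}$. A full bracket on all the results is therefore won by $z_t$.

There are $\lambda$ steps of $O(\log N)$ rounds each. The final bracket contains $y$, so it is full.
\end{proof}

\section{Brackets and the Copeland Score}\label{sec:copeland}

For a list $X$ of length $N$, define the normalized score
\[
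\sigma_X(v)=\frac1N\Big(|\{j:v\succ x_j\}|+\tfrac12|\{j:v=x_j\}|\Big).
\]

\begin{theorem}\label{thm:lists}
For every $\varepsilon>0$ and $N\ge2$ there is a full bracket of depth $O_\varepsilon(\log N)$ whose winner $w$ satisfies, on every list $X$,
\[
\sigma_X(w)\ge\max\Big\{\tfrac12,\ \tfrac34\max_k\sigma_X(x_k)\Big\}-\varepsilon .
\]
\end{theorem}

For $n$ distinct players, $n\sigma_X(v)=out(v)+\frac12$, and the largest out-degree is at least $(n-1)/2$. So Theorem~\ref{thm:lists}, applied with $\varepsilon/4$, gives the bounds of Theorem~\ref{thm:main}. The construction takes polynomial time, since it combines explicit formulas with finitely many brackets from Lemma~\ref{lem:select}.

We first sketch the argument. Theorem~\ref{thm:compile} reveals the result of a match only when the two players lie in different cells of a small tuple. The hidden matches group the players into approximate modules. We estimate scores by counting each hidden match as a draw, choose a suitable group, and repeat the construction inside it. The chosen group contains at most $4/5$ of the list, so the error shrinks geometrically. The details follow.

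Let $X$ be nontrivial. For a label $j$ and a \emph{level} $i\ge0$, let $\Out_i(j)$ be the set of labels $k$ such that $x_j\succ x_k$ and these two players lie in different cells of some $A_J$ with $j,k\in J$ and $|J|\le i+2$. Let $\In_i(j)=\{k:j\in\Out_i(k)\}$. Let $\Tie_i(j)$ consist of the remaining labels, including $j$. As $i$ grows, $\Out_i(j)$ and $\In_i(j)$ grow and $\Tie_i(j)$ shrinks. Table~\ref{tab} names the associated quantities. Note that $\sigma_X(x_j)\le u_i(j)$, and that $u_i(j)$ is nonincreasing in $i$.

\begin{table}[ht]
\centering
\begin{tabular}{|c|}
\hline
\textbf{Notation}\\ \hline
$o_i(j)=|\Out_i(j)|/N,\qquad p_i(j)=|\Tie_i(j)|/N,\qquad q_i(j)=|\In_i(j)|/N$\\ \hline
$\mu_i(j)=o_i(j)+p_i(j)/2,\qquad u_i(j)=o_i(j)+p_i(j)=1-q_i(j)$\\ \hline
\end{tabular}
\caption{Score estimates at level $i$.}\label{tab}
\end{table}

We need two properties of these sets. First, $\In_0(j)\neq\emptyset$. Indeed, $A_j$ has at least three blocks, so some $x_k$ in another cell of $A_j$ beats $x_j$, and the two remain in different cells of $A_{\{j,k\}}$. Second,
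\begin{equation}\label{eq:tie}
k\in\Tie_{i+1}(j)\quad\Longrightarrow\quad
\Out_i(j)\subseteq\Out_{i+1}(k)\ \text{ and }\ \In_i(j)\subseteq\In_{i+1}(k).
\end{equation}
To see this, suppose $x_j$ and $x_l$ lie in different cells of $A_J$, where $j,l\in J$ and $|J|\le i+2$. They lie in different cells of $A_{J\cup\{k\}}$ too, while $x_j$ and $x_k$ share a cell there. Players in one cell have the same result against any player in another cell.

\begin{lemma}\label{lem:group}
Let $0<\delta\le1/40$, $m=\lceil2/\delta^2\rceil$, and $\ell=2m+1$. There are a label $j$ and a level $i<2m$ such that
\begin{enumerate}
\item $p_i(j)-p_{i+1}(j)\le\delta$ and $p_{i+1}(j)\le4/5$;
\item $\mu_i(j)\ge\frac12-2\delta$;
\item $\mu_i(j)\ge\frac34u_\ell(k)-4\delta$ for all $k\notin\Tie_{i+1}(j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a level $i<2m$ \emph{stable} for $j$ if $p_i(j)-p_{i+2}(j)\le\delta$. These differences sum to at most $2$, so at most $2/\delta\le\delta m$ levels are unstable for each $j$. Let $\mu^*$ be the largest value of $\mu_i(j)$ over stable pairs $(j,i)$. For every $k$, the average of $\mu_i(k)$ over $m\le i<2m$ is at most $\mu^*+\delta$.

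Suppose that $I\ne\emptyset$ and $Z$ are disjoint sets of labels, with $Z\subseteq\Out_m(k)$ for all $k\in I$. At every level, each pair in $I$ contributes a total of $1/N$ to the two values of $\mu$. Each label also contributes $1/(2N)$ to its own value. Averaging over $k\in I$ and $m\le i<2m$ gives
\begin{equation}\label{eq:avg}
\mu^*\ge\frac{|Z|}N+\frac{|I|}{2N}-\delta .
\end{equation}
In particular, $\mu^*\ge\frac12-\delta$. Let $u^*=\max_ku_\ell(k)$.

\emph{Case 1: $\mu^*\ge\frac34u^*$.} Take a stable pair $(j,i)$ that attains $\mu^*$. Only the bound on $p_{i+1}(j)$ needs proof. Choose $k\in\In_0(j)$. By \eqref{eq:tie}, $\Tie_1(j)\subseteq\Out_1(k)$. Evaluating at a stable level of $k$ that is at least $1$, we get $\mu^*\ge p_1(j)\ge p_{i+1}(j)$. Also $\mu^*=\mu_i(j)\le1-p_{i+1}(j)/2$. Hence $p_{i+1}(j)\le2/3$.

\emph{Case 2: $\mu^*<\frac34u^*$.} Take $j$ with $u_\ell(j)=u^*$, and a level $i\le m-2$ that is stable for $j$. Write $o,p,q$ for $o_i(j),p_i(j),q_i(j)$. Then $o+p/2\le\mu^*<\frac34(o+p)$, so $o<p$.

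By \eqref{eq:tie}, we may apply \eqref{eq:avg} with $I=\In_i(j)$ and $Z=\Tie_{i+1}(j)$. This gives $p+q/2-2\delta\le\mu^*<\frac34(o+p)$. Together with $o<p$, it follows that
\begin{equation}\label{eq:opq}
p+2q\le3o+8\delta,\qquad q\le o+4\delta .
\end{equation}
The first inequality and $o\le1-p$ give $p\le\frac34+2\delta\le\frac45$. The second gives $\mu_i(j)=\frac12+\frac{o-q}2\ge\frac12-2\delta$. It remains to check the third condition.

If $k\in\Out_{i+1}(j)$, then \eqref{eq:tie} gives $\Tie_{i+2}(j)\subseteq\In_{i+2}(k)$. So $u_\ell(k)\le o+q+\delta\le2o+5\delta$, and
\[
\tfrac34u_\ell(k)\le\tfrac32o+4\delta\le o+\tfrac p2+4\delta .
\]

If $k\in\In_{i+1}(j)$, then \eqref{eq:tie}, with the roles of the labels exchanged, gives $\Tie_{i+2}(k)\subseteq\In_{i+2}(j)$. So $p_{i'}(k)\le q+\delta$ for all $i'\ge m$. Taking such an $i'$ that is stable for $k$, we obtain
\[
u_\ell(k)\le\mu_{i'}(k)+\tfrac12p_{i'}(k)\le\tfrac34(o+p)+\tfrac12(q+\delta).
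\]
By \eqref{eq:opq}, $p+6q\le7o+24\delta$. Therefore
\[
o+\tfrac p2-\tfrac34u_\ell(k)\ge\tfrac1{16}(7o-p-6q)-\tfrac38\delta\ge-2\delta. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lists}]
The statement is trivial for $\varepsilon=3/4$. We show that if it holds for a rational $\varepsilon\le3/4$ and all lengths, then it holds for $0.9\varepsilon$. A constant number of such steps proves the theorem. Put $\delta=\varepsilon/60$.

Let $X$ be nontrivial, and let $(j,i)$ be the first pair that satisfies the conditions of Lemma~\ref{lem:group}. Put
\[
K=\Tie_{i+1}(j),\qquad\kappa=|K|/N\le4/5,\qquad o=o_i(j).
\]
Let $X'$ be the list of length $N'=\lceil1/\delta\rceil N$ obtained by cycling through the players $x_k$, $k\in K$, in order of their labels.

We check that Theorem~\ref{thm:compile}(b) applies to each entry of $X'$, with $c=\ell+2$. Its label is computed from the outlines by a constant number of disjunctions, counts, comparisons, and divisions with remainder. Also,
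\[
o\ge\tfrac12-2\delta-\tfrac12\left(\tfrac45+\delta\right)>0.
\]
So by \eqref{eq:tie}, every $k\in K$ has $\Out_{i+1}(k)\ne\emptyset$, which puts $x_k$ in the top cycle of some $A_J$ with $k\in J$ and $|J|\le c$. Each entry of $X'$ is therefore the winner of a fixed full bracket of depth $O_\varepsilon(\log N)$.

Substitute these into the bracket for $\varepsilon$ and $N'$. The result is a full bracket $w$ of depth $O_\varepsilon(\log N)$. If $X$ is not nontrivial, $w$ is won by the player who beats all the others. That player has the largest score, and this score is at least $1/2$. So we may continue to assume that $X$ is nontrivial.

Write $\sigma_K$ for the score against the list $(x_k)_{k\in K}$. It differs from $\sigma_{X'}$ by at most $|K|/N'\le\delta$. Hence
\[
\sigma_K(w)\ge\tfrac12-\varepsilon-\delta,\qquad
\sigma_K(w)\ge\tfrac34\sigma_K(x_k)-\varepsilon-2\delta\quad(k\in K).
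\]
By \eqref{eq:tie}, each $x_k$ with $k\in K$ beats the players indexed by $\Out_i(j)$ and loses to those indexed by $\In_i(j)$. At most $\delta N$ labels lie outside these two sets and $K$. Thus
\[
o+\kappa\,\sigma_K(x_k)\le\sigma_X(x_k)\le o+\kappa\,\sigma_K(x_k)+\delta\qquad(k\in K).
\]
The winner $w$ is one of these players. It follows that
\[
\sigma_X(w)\ge o+\tfrac\kappa2-\tfrac45\varepsilon-\delta\ge\mu_i(j)-\tfrac45\varepsilon-2\delta .
\]
By Lemma~\ref{lem:group}, this is at least $\frac12-\frac45\varepsilon-4\delta$. For every $k\notin K$, it is also at least $\frac34\sigma_X(x_k)-\frac45\varepsilon-6\delta$. For $k\in K$ we have instead
\[
\sigma_X(w)\ge o+\tfrac34\kappa\,\sigma_K(x_k)-\tfrac45\varepsilon-2\delta\ge\tfrac34\sigma_X(x_k)-\tfrac45\varepsilon-3\delta .
\]
Since $\frac45\varepsilon+6\delta=0.9\varepsilon$, the proof is complete.
\end{proof}

\subsection{The value of an extra round}\label{sec:rounds}

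An ordinary SE tournament has guarantee $\log n$. The following bound shows that a few more rounds cannot help much.

\begin{theorem}\label{thm:lower}
A full bracket on $n$ players with $D$ rounds has guarantee at most $D\,2^D/n$.
\end{theorem}

\begin{proof}
Some player $v$ occupies at least one and at most $2^D/n$ leaves. Consider each match in which exactly one of the two sub-brackets contains $v$, and pick a player from the other sub-bracket. The set $S$ of picked players has size at most $D\,2^D/n$.

Let $v$ beat $S$, let $S$ beat all remaining players, and let those players beat $v$. By \eqref{eq:basic}, a sub-bracket that avoids $v$ and meets $S$ is won by a member of $S$. By induction, every sub-bracket containing $v$ is won by $v$. So $v$ wins, with $out(v)=|S|$.
\end{proof}

A bracket with guarantee $\Omega(n)$ must enter $\Omega(n)$ players, since the players left out may beat all those entered. Applying Theorem~\ref{thm:lower} to the entered players shows that it has at least $2\log n-\log\log n-O(1)$ rounds. With fewer rounds, each additional one is worth a constant factor on average.

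\begin{corollary}
Let $n$ be a large power of two, and let $\log\log n\le r\le\log n$. The best guarantee of a full bracket with $\log n+r$ rounds is $2^{\Theta(r)}$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:lower} gives the upper bound $2^r(\log n+r)\le2^{2r+1}$. For the lower bound, let $C\ge1$ be the constant of Theorem~\ref{thm:main} for $\varepsilon=1/6$, and put $t=\lfloor r/C\rfloor$. Split the players into groups of size $2^t$ and run the bracket of Theorem~\ref{thm:main} in each group. Then play an SE tournament among the group winners. This takes at most $\log n+r$ rounds, and every group winner beats at least $2^t/3$ players.
\end{proof}

Two questions remain open. One is whether $(2+o(1))\log n$ rounds suffice for a linear guarantee. The other is whether the exact guarantee $(n-1)/2$ can be reached in $O(\log n)$ rounds.

\end{document}
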